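\documentclass[11pt]{article}

\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{latexsym}

\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\conv}{conv}

\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}

\begin{document}

\title{On Lipschitz Extension\\ into Median Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Median spaces are a common generalization of real trees, CAT(0) cube complexes with their $\ell_1$ metric, and $L_1$.
We show that they satisfy Kirszbraun's theorem up to a universal constant: A Lipschitz map from a subset of separable Hilbert space into a complete, connected median space extends to the whole space, with its Lipschitz constant multiplied by at most $8000$.
Such a theorem was known for $L_1$ itself, by the recent solution of Ball's extension problem, and in finite rank, with a constant that grows with the rank.
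The main step passes from finite to arbitrary sets without any weak compactness in the target.
We also show that every complete, connected median space has metric Markov cotype two, and is an absolute retract, hence contractible.
\end{abstract}

\section{Introduction}
\label{sec:Introduction}
A metric space is median if any three of its points have exactly one point that lies between each two of them.
Spaces of this kind appear throughout geometry and group theory.
Actions on them characterize Kazhdan's property (T) and the Haagerup property \cite{cdh}, and they describe the asymptotic cones of mapping class groups \cite{bds}.
Those of finite rank, such as real trees and finite dimensional CAT(0) cube complexes, are fairly well understood.
Much less is known in infinite rank; see \cite{chatterji_messaci} for recent work.
There the examples include $L_1$, and also spaces with no linear structure and very little compactness, such as the measurable subsets of $[0,1]$ with the metric $|B\triangle B'|$.

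This paper asks whether Kirszbraun's extension theorem \cite{kirszbraun} survives, up to a constant factor, when the target is a median space.
For the target $L_1$, this is the extension problem raised by Ball \cite{ball} in 1992.
Two approaches are available.
The first changes the metric.
Bowditch \cite{bowditch} showed that a complete, connected median space of rank $n$ carries a CAT(0) metric within a factor $\sqrt{n}$ of the given one.
The space is therefore contractible, and by the theorem of Lang and Schroeder \cite{lang_schroeder}, maps from subsets of Hilbert space extend with a loss of $\sqrt{n}$.
This gives nothing in infinite rank.

The second approach is free of dimension.
Naor \cite{naor} recently solved Ball's problem for $L_1$, and it is shown in \cite{openai} that $\ell_1$ has metric Markov cotype two, the hypothesis on the target in the extension theorem of Ball and of Mendel and Naor \cite{ball,mendel_naor}.
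Every median space embeds in $L_1$, but these results do not pass to subsets, or even to closed linear subspaces \cite[Theorems 1.14 and 1.17]{mendel_naor}.
Moreover, the theorem of \cite{mendel_naor} adds only finitely many points to the domain.
The limit is then taken by retracting an ultrapower of the target onto the target.
This is possible for dual Banach spaces and complete CAT(0) spaces, but neither argument applies to a general median space.

We remove both difficulties, with no hypothesis on the rank.
The results are the following:
\begin{enumerate}
\item An extension theorem, in Section \ref{sec:Extension}.
If $X$ is a complete, connected median space and $A$ is a separable subset of a Hilbert space $H$, then every Lipschitz map $f:A\to X$ has an extension $G:H\to X$ with $\Lip(G)\leq 8000\,\Lip(f)$.
Both hypotheses on $X$ are necessary.
\item A passage from finite to arbitrary subsets of $\ell_2$ that uses no weak compactness, in Section \ref{sec:Finite}.
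This is the main step.
For the source space $\ell_2$, it also removes the duality hypothesis from Ball's theorem for Banach targets.
\item Metric Markov cotype two for all geodesic median spaces, with a constant no larger than that of $\ell_1$; Section \ref{sec:Extension}.
\item The fact that every complete, connected median space is an absolute retract, and in particular contractible; Section \ref{sec:Contractible}.
\item Two limitations, in Section \ref{sec:Obstructions}: The constant $8000$ cannot be replaced by any number below $\sqrt{2}$, and the $1$-Lipschitz maps on which the proofs rest cannot be made to fix a prescribed compact set.
\end{enumerate}
For finite cube complexes, items 1 and 3 can be deduced by combining \cite{naor,openai} with a projection due to Wright \cite{wright}, which we adapt in Section \ref{sec:Connection}.
To our knowledge, items 1, 3 and 4 were open for general median spaces.
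We do not treat nonseparable sets $A$.

\section{Background}
\label{sec:Background}
A point $z$ of a metric space is {\em between} $x$ and $y$ if $d(x,z)+d(z,y)=d(x,y)$.
In a median space, $m(x,y,z)$ denotes the unique point between each two of $x,y,z$.
All our spaces are nonempty, and all vector spaces are real.
We write $|\cdot|$ for the norm of the source Hilbert space and $\|\cdot\|$ for that of the target.

In $L_1=L_1(\Omega,\mu)$, both betweenness and the median are determined pointwise almost everywhere.
Thus a set $B$ is between $B'$ and $B''$ when $B'\cap B''\subset B\subset B'\cup B''$, and the median of three sets is their majority vote.
Here and below, sets are identified with their indicator functions, modulo null sets.
By \cite[Theorem 1.1]{cdh}, every median space $X$ is isometric to a family of sets of finite measure: A point corresponds to the set of walls that separate it from a base point.
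Isometric embeddings preserve medians, so we may and do assume that
\begin{equation}
\label{eq:model}
X\subset L_1(\Omega,\mu) \mbox{ consists of sets, and is closed under majority vote.}
\end{equation}

A complete, connected median space is geodesic \cite{bowditch}.
Indeed, $z\mapsto m(x,y,z)$ is continuous, fixes $x$ and $y$, and takes its values between them.
Its image is connected, so it contains a midpoint of $x$ and $y$, and completeness turns midpoints into geodesics.

We need the solution of Ball's problem only in the following form.
A proof with the stated constant is included in the Appendix.

\begin{lemma}[cf.\ \cite{naor,openai}]
\label{lem:L1}
Let $A$ be a finite subset of a Hilbert space $H$, and let $f:A\to L_1$ take its values among indicator functions.
Then $f$ has an extension $F:H\to L_1$ with $\Lip(F)\leq 24\,\Lip(f)$.
\end{lemma}

The values of $F$ are no longer sets, and our task is to return them to $X$.
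Say that a subset $X$ of a Banach space $E$ has {\em property} (R) if
\begin{quote}
for every finite $S\subset X$ there is a $1$-Lipschitz map $r:E\to X$ that fixes each point of $S$.
\end{quote}
A $1$-Lipschitz map that fixes a $\delta/2$-net of a set moves no point of the set by more than $\delta$.
So, given $\delta>0$ and a totally bounded $T\subset X$, we can require in addition that
\begin{equation}
\label{eq:net}
\|r(z)-z\|\leq\delta \mbox{ for all } z\in T.
\end{equation}

Lipschitz constants will be estimated along line segments parametrized by arc length.
For a Banach valued map $g$ on such a segment, put
$$ \|\dot g(t)\|=\limsup_{s\to 0}\frac{\|g(t+s)-g(t)\|}{|s|}. $$
If $g$ is locally Lipschitz and $\|\dot g\|\leq L$ almost everywhere, then $g$ is $L$-Lipschitz.
For maps into finite dimensional spaces, the dot is the usual derivative.

\section{Connection to Cube Complexes}
\label{sec:Connection}
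In this section, we verify property (R) for geodesic median spaces.
The ingredients have precedents.
Finite median algebras are determined by relations between pairs of coordinates \cite{baker_pixley}, and they span cube complexes in the ambient space \cite{bowditch}.
Median graphs are retracts of hypercubes \cite{bandelt}, and Step 2 below is a weighted form of the contractive projection in \cite{wright}.

\begin{lemma}
\label{lem:R}
Let $X$ be a geodesic median space as in (\ref{eq:model}), and let $S\subset X$ be finite.
There are an integer $N$ and $1$-Lipschitz maps
$$ \pi:L_1\to\ell_1^N \quad\mbox{and}\quad \Psi:\ell_1^N\to X $$
such that $\Psi\circ\pi$ fixes each point of $S$.
In particular, $X$ has property (R).
\end{lemma}

\noindent {\bf Proof:}
We may enlarge $S$ so that it is nonempty and closed under medians.
It stays finite, since it stays inside a finitely generated ring of sets.
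For $B\in S$, replacing each function $u$ by $1-u$ on $B$ is an isometry of $L_1$ onto itself that preserves (\ref{eq:model}).
We may therefore also assume $\emptyset\in S$.
\smallskip

\noindent {\em Step 1: Coordinates.}
Divide the union of the members of $S$ into non-null pieces $W_1,\ldots,W_N$, according to which members contain a given point.
Put $\mu_i=\mu(W_i)$, and identify $\ell_1^N$ with $\mathbb{R}^N$ under the norm $\sum_i\mu_i|\xi_i|$.
The map
$$ \pi(u)_i=\frac{1}{\mu_i}\int_{W_i}u\,d\mu $$
is $1$-Lipschitz.
It identifies $S$ with a subset of $\{0,1\}^N$ that contains $0$ and is closed under medians.
The $N$ coordinates are distinct, nonzero functions on $S$.

For $i\neq j$, write $i\perp j$ if $s_is_j=0$ for all $s\in S$, and $i\prec j$ if $s_j\leq s_i$ for all $s\in S$.
The relation $\prec$ is a strict partial order, and we number the pieces so that $i\prec j$ implies $i<j$.
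Let
\begin{equation}
\label{eq:C}
C=\big\{\xi\in[0,1]^N \, : \, \xi_i\xi_j=0 \mbox{ if } i\perp j, \;\; (1-\xi_i)\xi_j=0 \mbox{ if } i\prec j\big\}.
\end{equation}
We claim that
\begin{equation}
\label{eq:vertices}
C\cap\{0,1\}^N=S.
\end{equation}
Clearly $S\subset C$.
Conversely, let $\xi\in C\cap\{0,1\}^N$.
By the definition of the two relations, and since $0\in S$, on any set of at most two coordinates $\xi$ agrees with some element of $S$.
Let $J$ be a set of at least three coordinates, and pick distinct $j_1,j_2,j_3\in J$.
If three elements of $S$ agree with $\xi$ on $J\setminus\{j_1\}$, $J\setminus\{j_2\}$ and $J\setminus\{j_3\}$, respectively, then their median agrees with $\xi$ on $J$.
Induction on the size of $J$ gives (\ref{eq:vertices}).
\smallskip

\noindent {\em Step 2: A retraction onto $C$.}
To each constraint in (\ref{eq:C}) associate two nonnegative functions on $[0,1]^N$:
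$$ (\alpha,\beta)=(\mu_i\xi_i,\mu_j\xi_j) \mbox{ if } i\perp j, \qquad (\alpha,\beta)=\big(\mu_i(1-\xi_i),\mu_j\xi_j\big) \mbox{ if } i\prec j. $$
The constraint reads $\min\{\alpha,\beta\}=0$.
Its {\em move} subtracts $\min\{\alpha,\beta\}$ from both $\alpha$ and $\beta$, and leaves the other coordinates alone:
$$ (\alpha,\beta)\mapsto\big((\alpha-\beta)_+,(\beta-\alpha)_+\big). $$
Each move maps $[0,1]^N$ into itself and fixes $C$.
It is $1$-Lipschitz, because $|a_+-b_+|+|(-a)_+-(-b)_+|=|a-b|$ for real $a,b$.

A move displaces $\xi$ by $2\min\{\alpha,\beta\}$, and lowers the nonnegative quantity $\sum_i i\,\mu_i\xi_i$ by at least $\min\{\alpha,\beta\}$.
If the moves are repeated in cyclic order, the displacements are therefore summable, and the iterates converge to a point that satisfies every constraint.
The limit map is $1$-Lipschitz.
Preceding it by truncation of the coordinates to $[0,1]$ gives a $1$-Lipschitz retraction $R:\ell_1^N\to C$.
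\smallskip

\noindent {\em Step 3: Embedding $C$ in $X$.}
Let $e_1,\ldots,e_N$ be the standard basis, and $s^i=\sum_{k\prec i}e_k$.
Both $s^i$ and $s^i+e_i$ satisfy the constraints: Their supports are downward closed for $\prec$, and are contained in the support of any $s\in S$ with $s_i=1$.
By (\ref{eq:vertices}), they belong to $S$.

A geodesic in $X$ between the corresponding two sets consists of nested sets.
It thus provides an increasing family $W_i(t)\subset W_i$, $0\leq t\leq 1$, with $\mu(W_i(t))=t\mu_i$.
Define
$$ \Phi(\xi)=\bigcup_i W_i(\xi_i), \qquad \xi\in[0,1]^N. $$
This is an isometric embedding into $L_1$ that preserves medians and inverts $\pi$ on $S$.
The set $Z=\Phi^{-1}(X)$ is closed under medians, and contains $S$ and all the points $s^i+te_i$.

Let $\xi\in C$, let $J=\{i:0<\xi_i<1\}$, and let $s$ be obtained from $\xi$ by setting the coordinates in $J$ to zero.
Any rounding of these coordinates preserves the constraints.
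Hence $s$, the points $s+e_i$ for $i\in J$, and $\bar s=s+\sum_{i\in J}e_i$ all belong to $S$.
It follows that
$$ s+\xi_ie_i=m\big(s,\,s+e_i,\,s^i+\xi_ie_i\big)\in Z \quad\mbox{for } i\in J. $$
If $\zeta,\zeta'\leq\bar s$, then $m(\zeta,\zeta',\bar s)$ is the coordinatewise maximum of $\zeta$ and $\zeta'$.
Since $\xi$ is the maximum of $s$ and the points $s+\xi_ie_i$, we get $\xi\in Z$.
Thus $\Phi(C)\subset X$, and $\Psi=\Phi\circ R$ is as required. $\Box$

\section{From Finite to Arbitrary Sets}
\label{sec:Finite}
Lemmas \ref{lem:L1} and \ref{lem:R} extend the restriction of $f$ to any finite set.
As the set grows, these extensions need not converge, and their weak limits need not take values in $X$.
We instead blend each extension into its predecessors, with weights that depend on the point.
Many extensions may contribute at one point, so the derivatives of the weights have to be summable.
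This is arranged by building the weights from the tails of an orthonormal expansion.
Cutoffs that depend on tails were used by Kalton \cite[Section 5]{kalton} to retract certain biduals.

\begin{proposition}
\label{prop:global}
Let $X$ be a closed subset of a Banach space $E$, with property (R).
Let $A\subset\ell_2$ and $f:A\to X$.
Suppose that the restriction of $f$ to each finite subset of $A$ has an $L$-Lipschitz extension from $\ell_2$ to $E$.
Then $f$ has a $332L$-Lipschitz extension from $\ell_2$ to $X$.
\end{proposition}

\noindent {\bf Proof:}
We may assume $0\in A$ and $L=1$, so that $f$ is $1$-Lipschitz.
Let $D(x)=\dist(x,A)$.
\smallskip

\noindent {\em Step 1: Scales.}
For $j\geq 1$, let $b_j(s)$ be the distance from $s\in\mathbb{R}$ to the complement of the interval $(2^{j-2},2^{j+1})$.
At most three of the $b_j$ are nonzero at any $s$, and $b_j(s)\geq s/2$ for $2^{j-1}<s\leq 2^j$.
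For $x=(x_j)\in\ell_2$ and $n\geq 0$, define
\begin{equation}
\label{eq:sigma}
y_j(x)=\big(x_j,\,2^{-j},\,b_j(|x|)\big)\in\mathbb{R}^3, \qquad \sigma_n(x)=\Big(D(x)^2+\sum_{j>n}|y_j(x)|^2\Big)^{1/2}.
\end{equation}
The map $x\mapsto(y_j(x))_j$ is $2$-Lipschitz into $\ell_2(\mathbb{R}^3)$, so each $\sigma_n$ is $\sqrt{5}$-Lipschitz.
Also $\sigma_n\geq 2^{-n-1}$, and $\sigma_n$ decreases to $D$ pointwise.

There are finite sets $\{0\}=A_0\subset A_1\subset\cdots\subset A$ such that
\begin{equation}
\label{eq:An}
\dist(x,A_n)\leq 3\sigma_n(x) \mbox{ for all } x\in\ell_2.
\end{equation}
For $n=0$, this holds because $|x|\leq\sigma_0(x)$.
For $n\geq 1$, let $B_n$ be the ball of radius $2^n$ in the span of the first $n$ basis vectors.
By compactness, we can choose $A_n\supset A_{n-1}$ so that $\dist(z,A_n)\leq D(z)+2^{-n-1}$ for $z\in B_n$.
If $|x|\leq 2^n$, and $z\in B_n$ is the orthogonal projection of $x$ onto that span, then
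$$ \dist(x,A_n)\leq 2|x-z|+D(x)+2^{-n-1}\leq\sqrt{6}\,\sigma_n(x). $$
If $|x|>2^n$, then $b_j(|x|)\geq|x|/2$ for some $j>n$, and $\dist(x,A_n)\leq|x|\leq 2\sigma_n(x)$.
\smallskip

\noindent {\em Step 2: The iteration.}
Let $u_n:\ell_2\to E$ be a $1$-Lipschitz extension of $f|_{A_n}$.
By first projecting onto $\conv A_n$, we may assume that its range is compact.
Starting from the constant map $G_0=f(0)$, set
\begin{equation}
\label{eq:iteration}
G_n=r_n\big(q_nG_{n-1}+(1-q_n)u_n\big), \qquad q_n=\frac{\sigma_n^2}{\sigma_{n-1}^2}=1-\frac{|y_n|^2}{\sigma_{n-1}^2}.
\end{equation}
Here $r_n:E\to X$ is a $1$-Lipschitz map that fixes $f(A_n)$ and moves each point in the range of $G_{n-1}$ by at most $2^{-n}$.
It exists by (\ref{eq:net}), since by induction each $G_n$ has totally bounded range in $X$.
Each $G_n$ is locally Lipschitz.
\smallskip

\noindent {\em Step 3: The iterates stay near the data.}
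Fix $x$, and omit it from the notation.
Let $a_n$ be a point of $A_n$ nearest to $x$, and let $\delta_n=\|G_n-f(a_n)\|$.
We show by induction that
\begin{equation}
\label{eq:near}
\delta_n\leq 36\,\sigma_n.
\end{equation}
We have $\delta_0=0$.
Given $n\geq 1$, let $k$ be the least index $k\geq 1$ with $\sigma_k\leq 2\sigma_n$.
For $k\leq j\leq n$, the map $r_j$ fixes $f(a_k)$, and $\|u_j-f(a_k)\|\leq|x-a_k|\leq 6\sigma_n$ by (\ref{eq:An}).
Therefore
$$ \|G_j-f(a_k)\|\leq q_j\|G_{j-1}-f(a_k)\|+(1-q_j)\,6\sigma_n. $$
Iterate this from $j=k$ to $j=n$.
The product of the $q_j$ telescopes, and (\ref{eq:An}) gives $|a_{k-1}-a_k|\leq 6\sigma_{k-1}$ and $|a_k-a_n|\leq 9\sigma_n$.
We obtain
$$ \delta_n\leq\frac{\sigma_n^2}{\sigma_{k-1}^2}\big(\delta_{k-1}+6\sigma_{k-1}\big)+15\sigma_n. $$
If $k=1$, the first term is at most $6\sigma_n$.
If $k>1$, then $\sigma_{k-1}>2\sigma_n$, and by the induction hypothesis it is at most $21\sigma_n$.
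This proves (\ref{eq:near}).
Since $u_n(a_{n-1})=f(a_{n-1})$, we deduce
\begin{equation}
\label{eq:gap}
\|G_{n-1}-u_n\|\leq\delta_{n-1}+|x-a_{n-1}|\leq 39\,\sigma_{n-1}.
\end{equation}

\noindent {\em Step 4: A uniform Lipschitz bound.}
Restrict all maps to a line.
By (\ref{eq:iteration}) and (\ref{eq:gap}), almost everywhere on it
$$ \|\dot G_n\|\leq q_n\|\dot G_{n-1}\|+(1-q_n)+39\,\sigma_{n-1}|\dot q_n|. $$
As $G_0$ is constant, it follows that
\begin{equation}
\label{eq:duhamel}
\|\dot G_n\|\leq 1+39\sum_{j=1}^n\frac{\sigma_n^2}{\sigma_j^2}\,\sigma_{j-1}|\dot q_j|.
\end{equation}
Differentiating the second expression for $q_j$ in (\ref{eq:iteration}) gives
$$ \sigma_{j-1}|\dot q_j|\leq\frac{2|y_j|\,|\dot y_j|}{\sigma_{j-1}}+\frac{2\sqrt{5}\,|y_j|^2}{\sigma_{j-1}^2}. $$
The numbers
$$ c_j=\frac{\sigma_n^2\,|y_j|^2}{\sigma_j^2\,\sigma_{j-1}^2}=\frac{\sigma_n^2}{\sigma_j^2}-\frac{\sigma_n^2}{\sigma_{j-1}^2}, \qquad 1\leq j\leq n, $$
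have sum at most $1$.
Using $\sigma_n\leq\sigma_j$, the bound $\sum_j|\dot y_j|^2\leq 4$, and the Cauchy--Schwarz inequality, we find that the sum in (\ref{eq:duhamel}) is at most
$$ 2\sum_{j=1}^n\sqrt{c_j}\,|\dot y_j|+2\sqrt{5}\sum_{j=1}^nc_j\leq 4+2\sqrt{5}. $$
Hence $\Lip(G_n)\leq 1+39(4+2\sqrt{5})<332$.
\smallskip

\noindent {\em Step 5: Convergence.}
By (\ref{eq:gap}) and the choice of $r_n$,
$$ \|G_n-G_{n-1}\|\leq 39(1-q_n)\sigma_{n-1}+2^{-n}\leq 78(\sigma_{n-1}-\sigma_n)+2^{-n}, $$
which is summable at every point.
Since $X$ is closed, $G_n$ converges pointwise to a $332$-Lipschitz map $G:\ell_2\to X$.
For $x\in A$, estimates (\ref{eq:An}) and (\ref{eq:near}) give $\|G_n(x)-f(x)\|\leq 39\,\sigma_n(x)$, and $\sigma_n(x)\to D(x)=0$.
So $G$ extends $f$. $\Box$
\medskip

\noindent {\bf Remark 1:}
Property (R) is trivial when $X=E$.
In this case the proposition shows that Ball's theorem for the source $\ell_2$ holds for {\em every} Banach space $E$ of metric Markov cotype two, whether or not it is a dual space; compare \cite[Corollary 1.13]{mendel_naor}.

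Indeed, let $A'\subset A$ be finite.
By \cite[Theorem 1.11]{mendel_naor}, $f|_{A'}$ has an $L$-Lipschitz extension to any finite superset, where $L/\Lip(f)$ depends only on the cotype constant.
Extend it to a $\delta$-net of a large ball in the span of $A'$, and compose with a Borel nearest point map onto the net.
Then, as in \cite{begun}, convolve with a smooth probability density supported in a ball of radius $\eta$.
Near $\conv A'$, the result $u$ satisfies $\|u(x)-u(x')\|\leq L(|x-x'|+2\delta)$, and its second derivatives are bounded independently of $\delta$.
Comparison with difference quotients of step $\sqrt{\delta}$ gives $\Lip(u)\leq L+O(\sqrt{\delta})$ on $\conv A'$.
The errors at the points of $A'$ are at most $L(\eta+\delta)$, and can be removed with fixed bump functions.
Taking $\eta$ and then $\delta$ small, and projecting onto $\conv A'$, verifies the hypothesis of Proposition \ref{prop:global} with constant $2L$. $\Box$

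\section{Extension into Median Spaces}
\label{sec:Extension}
We can now prove the main result.

\begin{proposition}
\label{prop:main}
Let $X$ be a complete, connected median space, and let $A$ be a separable subset of a Hilbert space $H$.
Every Lipschitz map $f:A\to X$ has an extension $G:H\to X$ with
$$ \Lip(G)\leq 8000\,\Lip(f). $$
Conversely, a median space is complete and connected if every Lipschitz map into it from a subset of $\mathbb{R}$ has a Lipschitz extension to $\mathbb{R}$.
\end{proposition}

\noindent {\bf Proof:}
The closed span of $A$ is the range of an orthogonal projection, and embeds isometrically in $\ell_2$.
It therefore suffices to treat $H=\ell_2$.
In the model (\ref{eq:model}), the space $X$ is closed and geodesic, so it has property (R) by Lemma \ref{lem:R}.
By Lemma \ref{lem:L1}, Proposition \ref{prop:global} applies with $L=24\,\Lip(f)$, and $332\cdot 24<8000$.

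For the converse, extending from two points produces a path between any two points of the space.
A Cauchy sequence has a subsequence $(x_k)$ for which $2^{-k}\mapsto x_k$ is Lipschitz, and the value of an extension at $0$ is its limit. $\Box$
\medskip

Next, recall from \cite{mendel_naor} that a metric space has {\em metric Markov cotype two} with constant $M$ if the following holds.
For every stochastic matrix $P$ reversible with respect to a probability vector $\nu$, every integer $t\geq 1$, and all points $x_i$, there are points $z_i$ with
\begin{multline}
\label{eq:cotype}
\sum_i\nu_i\,d(x_i,z_i)^2+t\sum_{i,j}\nu_iP_{ij}\,d(z_i,z_j)^2\\
\leq M^2\sum_{i,j}\nu_i\Big(\frac{1}{t}\sum_{s=1}^tP^s\Big)_{ij}d(x_i,x_j)^2.
\end{multline}
The theorem of \cite{openai} is that $\ell_1$ has this property for some finite $M$.

\begin{proposition}
\label{prop:cotype}
Every geodesic median space $X$ has metric Markov cotype two, with any constant $M$ that is valid for $\ell_1$.
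\end{proposition}

\noindent {\bf Proof:}
Apply Lemma \ref{lem:R} to the set of the $x_i$.
Choose points of $\ell_1$ that satisfy (\ref{eq:cotype}) for the data $\pi(x_i)\in\ell_1^N\subset\ell_1$, project them onto $\ell_1^N$, and apply $\Psi$.
These maps are $1$-Lipschitz and send $\pi(x_i)$ to $x_i$, so the left side does not increase.
The right side is unchanged, since $\pi$ is isometric on the $x_i$. $\Box$

\section{Contractibility of Median Spaces}
\label{sec:Contractible}
A path connected space with a continuous median has trivial homotopy groups; see \cite{vanmill_vandevel,bbs}.
This does not by itself imply contractibility, unless one already knows that the space is, for instance, an absolute neighborhood retract.
We obtain the stronger property from a version of (R) for compact sets.

\begin{lemma}
\label{lem:compact}
Let $X$ be a closed subset of a Banach space $E$, with property (R).
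For every compact $K\subset E$ and $0<\eps\leq 1$, there is a $(1+\eps)$-Lipschitz map $\rho:K\to X$ that fixes each point of $K\cap X$.
\end{lemma}

\noindent {\bf Proof:}
Enlarging $K$, we may assume that it is convex and that $Y=K\cap X$ is nonempty.
Let $D(z)=\dist(z,Y)$, and for $k\geq 1$ put
$$ \gamma_k=\frac{\eps}{3}\,2^{-k}, \qquad \eta_k=2^{-k}e^{-1/\gamma_k}, \qquad L_k=1+3\sum_{j<k}\gamma_j\leq 1+\eps. $$
We construct $L_k$-Lipschitz maps $g_k:K\to X$ that move each point of $Y$ by at most $\eta_k$.
The map $g_1$ is provided by (\ref{eq:net}).
Given $g_k$, we have
\begin{equation}
\label{eq:displacement}
\|g_k(z)-z\|\leq\eta_k+3D(z) \mbox{ for } z\in K.
\end{equation}
Define
$$ s(z)=\Big(1-\gamma_k\log\big(1+3D(z)/\eta_k\big)\Big)_+, \qquad h(z)=\big(1-s(z)\big)g_k(z)+s(z)\,z. $$
The map $h$ fixes $Y$.
Along segments, $|\dot s|\leq 3\gamma_k/(\eta_k+3D)$, so (\ref{eq:displacement}) gives $\Lip(h)\leq L_k+3\gamma_k=L_{k+1}$.
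Where $s>0$ we have $\eta_k+3D<2^{-k}$, so $\|h-g_k\|\leq 2^{-k}$ throughout $K$.

Let $g_{k+1}=r\circ h$, where $r$ satisfies (\ref{eq:net}) with $T=Y\cup g_k(K)$ and $\delta=\eta_{k+1}$.
This map has the required properties, and $\|g_{k+1}-g_k\|\leq 2^{-k}+\eta_{k+1}$.
The maps $g_k$ therefore converge uniformly, and their limit is $\rho$. $\Box$

\begin{proposition}
\label{prop:AR}
Every complete, connected median space $X$ is an absolute retract for metric spaces.
In particular, it is contractible.
\end{proposition}

\noindent {\bf Proof:}
Banach spaces are absolute retracts \cite{dugundji}, so it suffices to retract $L_1$ continuously onto $X$ in the model (\ref{eq:model}).
We follow Dugundji's construction, with a substitute for convex combinations.

Let $D(z)=\dist(z,X)$.
Take a locally finite partition of unity $\psi=(\psi_v)$ on $L_1\setminus X$, with each $\psi_v$ supported in the ball of radius $D(z_v)/2$ about some point $z_v$.
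Choose $x_v\in X$ with $\|x_v-z_v\|\leq 2D(z_v)$.
Then
\begin{equation}
\label{eq:dugundji}
\|z-x_v\|\leq 5D(z) \mbox{ whenever } \psi_v(z)>0.
\end{equation}

For a finite set $J$ of indices, let $\Delta_J$ be the simplex of probability vectors supported in $J$, and let $d_J$ be the diameter of $X_J=\{x_v:v\in J\}$.
Put $\kappa_k=\prod_{j=1}^k(1+2^{-j})<3$.
By induction on $k=|J|$, we define a map $g$ into $X$ on the union of these simplices, continuous on each of them, such that
\begin{equation}
\label{eq:simplex}
\dist\big(g(\lambda),X_J\big)\leq\kappa_k\,d_J \mbox{ for } \lambda\in\Delta_J.
\end{equation}
Send the vertex $v$ to $x_v$.
For $k\geq 2$, the map is already defined on $\partial\Delta_J$.
Extend it to $\tilde g:\Delta_J\to L_1$ by sending the barycenter to a point of $X_J$ and interpolating linearly along the segments from the barycenter to the boundary.

For each such segment, the induction hypothesis provides $v\in J$ such that the images of both endpoints, and hence the image of the whole segment, lie within $\kappa_{k-1}d_J$ of $x_v$.
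Let $g=\rho\circ\tilde g$, with $\rho$ given by Lemma \ref{lem:compact} for $K=\tilde g(\Delta_J)$ and $\eps=2^{-k}$.
Since $\rho$ fixes $g(\partial\Delta_J)$, which contains $X_J$, the boundary values are unchanged and (\ref{eq:simplex}) holds.

Define $R(z)=g(\psi(z))$ off $X$, and $R(z)=z$ on $X$.
By local finiteness, $R$ is continuous off $X$.
By (\ref{eq:dugundji}) and (\ref{eq:simplex}), $\|R(z)-z\|\leq 35D(z)$, so $R$ is continuous at the points of $X$ as well.
For any $x_0\in X$, the homotopy $R((1-t)x+tx_0)$ contracts $X$. $\Box$
\medskip

\noindent {\bf Remark 2:}
Lemma \ref{lem:compact} transfers to $X$ any extension theorem for $L_1$ valued maps on a {\em compact} metric space, at the cost of a factor $1+\eps$: One extends into $L_1$ and applies the lemma to the range.
For the same reason, a Lipschitz cycle in $X$ has the same filling volume in $X$ as in $L_1$.
Gromov's isoperimetric inequalities for Banach spaces \cite{gromov}, whose constants depend only on the dimension of the cycle, therefore hold in all complete, connected median spaces. $\Box$

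\section{Two Obstructions}
\label{sec:Obstructions}
For complete CAT(0) targets, Kirszbraun's theorem holds with no loss at all.
One may ask whether the losses above are artifacts of the proofs.
They cannot be removed entirely.

\begin{proposition}
The constant in Proposition \ref{prop:main} cannot be taken smaller than $\sqrt{2}$.
Lemma \ref{lem:compact} fails for $\eps=0$ when $X$ is the median space of measurable subsets of $[0,1]$.
\end{proposition}

\noindent {\bf Proof:}
Let $n=2^k$.
The Hadamard code consists of the $n$ points $(a\cdot b \bmod 2)_{b\neq 0}$ of $\{0,1\}^{n-1}\subset\ell_1^{n-1}$, where $a,b\in\{0,1\}^k$.
Their mutual distances are $n/2$.
Each coordinate equals $1$ for exactly half of them, so the average distance from any point of $\ell_1^{n-1}$ to the code is at least $(n-1)/2$.
Map the vertices of a regular Euclidean simplex of side $n/2$ isometrically onto the code.
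The circumradius of the simplex is $\frac{n}{2}\sqrt{(n-1)/(2n)}$.
Any extension to its center thus has Lipschitz constant at least $\sqrt{2(n-1)/n}$.

For the second claim, let $K\subset L_1[0,1]$ consist of the constant function $\frac{1}{2}$, the dyadic intervals, and their complements.
It contains $[0,1]$ and $\emptyset$, and is compact.
Suppose $\rho:K\to X$ is $1$-Lipschitz and fixes $K\cap X$, and let $B=\rho(\frac{1}{2})$.
For every dyadic interval $I$, both $|B\triangle I|$ and $|B\triangle I^c|$ are at most $\frac{1}{2}$.
Their sum is $1$, so both equal $\frac{1}{2}$.
In particular $|B|=\frac{1}{2}$, and then $|B\cap I|=|I|/2$ for every $I$.
This contradicts the Lebesgue density theorem. $\Box$

\section{Appendix}
\label{sec:Appendix}
We prove Lemma \ref{lem:L1}, and claim no novelty for the argument.
The idea of deducing the statement from Kirszbraun's theorem by way of a H\"older map is Naor's \cite{naor}; for the cubic cutoff, compare \cite{openai}.

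Assume $0\in A$ and $\Lip(f)=1$, and let $D(x)=\dist(x,A)$.
The Gaussian kernel is positive definite, so there is a map $\gamma$ from $H$ to the unit sphere of a Hilbert space $H'$ with $\langle\gamma(x),\gamma(x')\rangle=e^{-|x-x'|^2/2}$.
This map is $1$-Lipschitz.
Define
$$ \iota(x)(t)=\Big(1-\frac{D(x)}{t}\Big)_+\gamma\Big(\frac{x}{t}\Big)-\gamma(0), \qquad t>0. $$
Consider two points with $D(x)\leq D(x')$, and write $\ell=|x-x'|$.
The difference $\iota(x)(t)-\iota(x')(t)$ has norm at most $\min\{2,2\ell/t\}$, and vanishes for $t\leq D(x)$.
Since $\iota(0)=0$, the map $\iota$ takes values in $L_2((0,\infty);H')$, and
$$ \|\iota(x)-\iota(x')\|^2\leq 8\ell, \qquad D(x)\,\|\iota(x)-\iota(x')\|^2\leq 4\ell^2. $$
If $x,x'\in A$, then, because the values of $f$ are indicator functions,
$$ \|\iota(x)-\iota(x')\|^2=\int_0^\infty 2\big(1-e^{-\ell^2/2t^2}\big)\,dt=\sqrt{2\pi}\,\ell\geq\sqrt{2\pi}\,\|f(x)-f(x')\|_2^2. $$

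By Kirszbraun's theorem, the map $\iota(a)\mapsto f(a)\in L_2(\mu)$ extends to all of $L_2((0,\infty);H')$ with Lipschitz constant $(2\pi)^{-1/4}$.
Compose the extension with $\iota$, and truncate its values to $[0,1]$.
This yields an extension $h:H\to L_2(\mu)$ of $f$ with $0\leq h\leq 1$ and
\begin{equation}
\label{eq:h}
\|h(x)-h(x')\|_2^2\leq\frac{8\ell}{\sqrt{2\pi}}, \qquad D(x)\,\|h(x)-h(x')\|_2^2\leq\frac{4\ell^2}{\sqrt{2\pi}}.
\end{equation}

Let $\phi(s)=3s^2-2s^3$, the expected median of three independent bits of mean $s$.
Set $F(x)=\phi\circ h(x)$.
Since $0\leq\phi(s)\leq 3s^2$ on $[0,1]$, and $\phi$ fixes $0$ and $1$, the map $F$ takes values in $L_1$ and extends $f$.
For $z\in\{0,1\}$ we have $0\leq\phi'(s)\leq 6|s-z|$ on $[0,1]$, and hence
$$ |\phi(s)-\phi(s')|\leq 6|s-s'|\,|s-z|+3|s-s'|^2. $$
Apply this pointwise with $z=f(a)$, where $a\in A$ is nearest to $x$.
By (\ref{eq:h}), $\|h(x)-f(a)\|_2^2\leq 8D(x)/\sqrt{2\pi}$.
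The Cauchy--Schwarz inequality and (\ref{eq:h}) now give
\begin{align*}
\|F(x)-F(x')\|_1&\leq 6\,\|h(x)-h(x')\|_2\,\|h(x)-f(a)\|_2+3\,\|h(x)-h(x')\|_2^2\\
&\leq\frac{24\sqrt{2}+24}{\sqrt{2\pi}}\,\ell\leq 24\,\ell. \quad\Box
\end{align*}

\end{document}
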